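\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Invariant subspaces and level set measures]
{Translation invariant subspaces of $L^p$ and derivatives of level set measures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We settle two problems on closed translation invariant subspaces of $L^p(G)$.
For a non-compact second countable locally compact abelian group $G$, we prove that
all such subspaces are singly generated if and only if $p\geq 2$, and that for
$1\leq p<2$ some are not even finitely generated. Atzmon had shown in 1973 that
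single generation fails for $p<4/3$.
For $1<p<2$ and any discrete group $G$ with an infinite abelian subgroup, we construct
an increasing sequence of closed invariant subspaces of $\ell^p(G)$, with dense union,
all of which meet a fixed non-zero closed invariant subspace trivially.
This answers a question of Gaboriau in the range not covered by Monod and Petersen,
and obstructs the existence of an $\ell^p$-analogue of von Neumann dimension.
Both counterexamples come from the Fourier decay of transversal derivatives of measures on level sets.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By a classical theorem of N. Wiener, a closed translation invariant subspace of
$L^2(\bb{R})$ consists of the functions whose Fourier transforms vanish off a given
measurable set. No comparable description is available in $L^p$ when $p\neq 2$.
For $p=1$, the obstacle is the failure of \emph{spectral synthesis}, discovered by
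L. Schwartz \cite{schwartz} in $\bb{R}^3$ and established in general by P. Malliavin
\cite{mall}. For $1<p<2$, N. Lev and A. Olevskii \cite{lo} showed that the zero set of
$\hat f$ does not even determine whether the translates of $f$ span $L^p(\bb{R})$.
It is thus natural to ask which consequences of Wiener's theorem survive. Two of them
have been the subject of open problems.

The first is that every invariant subspace is \emph{singly generated}, that is, spanned
by the translates of one function. Let $G$ be a non-compact locally compact abelian group.
A. Atzmon proved that $L^1(G)$ has closed ideals that are not finitely generated
\cite{atz1}, and that $L^p(G)$ has an invariant subspace that is not singly generated
whenever $1\leq p<4/3$ \cite{atz2}. To our knowledge, the remaining exponents $p\neq 2$
have been undecided since then, even for $\bb{Z}$ and $\bb{R}$. We refer to
\cite[Chapter 13]{gm} for Atzmon's questions on invariant subspaces.

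The second is an \emph{intersection property}: if invariant subspaces $E_n$ increase to a
dense subspace, then every non-zero invariant subspace meets some $E_n$ non-trivially.
In $\ell^2(G)$, this holds for all discrete groups by the theory of von Neumann dimension.
M. Gromov \cite{gromov} raised the problem of finding such a dimension for invariant
subspaces of $\ell^p(G)$, and candidates were developed by A. Gournay \cite{gournay} and
B. Hayes \cite{hayes}. D. Gaboriau asked whether the intersection property holds in
$\ell^p(G)$. N. Monod and H. D. Petersen \cite{mp} showed that it fails if $2<p<\infty$
and $G$ has an infinite elementary amenable subgroup. We know of no earlier answer
for $1<p<2$, even when $G=\bb{Z}$. This range is of a different nature: here
$\ell^p\subseteq\ell^2$, so one cannot use subspaces whose spectra are disjoint null sets.

In this paper we solve the first problem for all $p$, and the second for all groups
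considered in \cite{mp}. For second countable non-compact abelian groups, single generation
holds precisely when $p\geq 2$, and finite generation fails for every $p<2$
(Theorems \ref{th_nfg} and \ref{th_single}). The intersection property fails for
every $1<p<2$ (Theorem \ref{th_int}).

Our starting point is an idea of V. S. Shulman, I. G. Todorov and L. Turowska
\cite[Proposition 3.3 and Section 6]{stt}. They observed that, in high dimensions,
the transversal derivative of the surface measure of the sphere has a Fourier transform
in $L^q$, and used interpolation to turn Schwartz's obstruction to synthesis into one
that is visible in the Schatten class $\mathcal{C}_q$. We replace spheres by the level sets
of a lacunary function $u$, for which derivatives of all orders have Fourier transforms in
$\ell^q$ for all $q>2$. Second derivatives then detect the number of generators of an
invariant subspace. If $u$ is unbounded, the level set measures can be made to depend
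\emph{analytically} on the level, and Gaboriau's question becomes one about
zeros of entire functions.

Several other ingredients are borrowed. The distributions $\int t^n e^{itu}\,dt$ are
Malliavin's \cite{mall}, and choosing $u$ at random is due to J.-P. Kahane \cite{kahane}.
The interpolation in Lemma \ref{l_tomas} follows P. Tomas \cite{tomas}. Derivatives of
Fourier transforms that vanish on a hypersurface were estimated, in a similar spirit, by
M. Goldberg and D. Stolyarov \cite{gs}. The sparse sums in Theorem \ref{th_single}
resemble those in \cite{fosz}. That a finite union of zero sets may be a set of uniqueness
is familiar from Bergman spaces \cite{horowitz}; see \cite{acp} for a recent instance
in the one-sided spaces $\ell^p_A$, $p>2$.

Section \ref{s_p} fixes terminology, and Section \ref{s_lac} constructs the lacunary
functions. The generation problem is solved in Section \ref{s_gen}. In Section \ref{s_int}
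we disprove the intersection property, first for discrete abelian groups and then, by
induction of subspaces, for larger groups. Section \ref{s_dim} contains the consequences
for $\ell^p$-dimension.

\smallskip

Throughout, $1\leq p<\infty$ and $p'$ is the conjugate exponent. For $p<2$ we put
$$\theta=\frac{2}{p}-1=1-\frac{2}{p'}\in(0,1].$$
The letters $C$ and $c$ stand for positive constants that may change from line to line.

\section{Preliminaries}\label{s_p}

Let $G$ be a locally compact group and $(\lambda_xf)(y)=f(x^{-1}y)$.
By an \emph{invariant subspace} of $L^p(G)$ we mean a closed subspace invariant under all
$\lambda_x$. A family of functions \emph{generates} the closed linear span of its translates.

\begin{definition}
An \emph{exhaustion} of $L^p(G)$ is an increasing sequence $(E_n)$ of invariant subspaces
with dense union. We say that $L^p(G)$ has the \emph{intersection property} if, for every
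exhaustion $(E_n)$ and every invariant subspace $F\neq\{0\}$, there is $n$ with
$E_n\cap F\neq\{0\}$.
\end{definition}

Abelian groups are written additively, and we use the convention
$\hat f(\gamma)=\int_G f(x)\gamma(x)\,dx$, $\gamma\in\widehat G$.

\begin{remark}\label{r_red}\rm
A locally compact abelian group $G$ has an open subgroup $\bb{R}^n\times K$ with $K$ compact
\cite[Theorem 2.4.1]{rudin}. Suppose that $G$ is non-compact. If $n\geq1$, then $G$ has an
infinite discrete subgroup. If $n=0$, then $G/K$ is infinite and discrete. In this case,
convolution with the Haar measure of $K$ is a bounded projection $Q$ on $L^p(G)$, commuting with
translations, whose range is naturally identified with $\ell^p(G/K)$.
\end{remark}

Let $D$ be an infinite discrete abelian group and $\Gamma=\widehat D$, equipped with its
Haar probability measure. Write $e_d(\gamma)=\gamma(d)$. For
$h=\sum_d a(d)e_d\in L^2(\Gamma)$ and $1\leq q\leq\infty$, let
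$$\|h\|_{(q)}=\|a\|_{\ell^q(D)}.$$
For $p\leq 2$, we identify $\ell^p(D)$ with
$A^p=\{h\in L^2(\Gamma):\|h\|_{(p)}<\infty\}$.
Translations become multiplications by the characters $e_d$.
Note that $\|gh\|_{(p)}\leq\|g\|_{(1)}\|h\|_{(p)}$.

Choose $d_1,d_2,\ldots\in D$ inductively, with $d_n$ outside the finite set of sums
$\sum_{j<n}\epsilon_jd_j$, $\epsilon_j\in\{0,\pm1\}$. Then no non-trivial sum of this form is
zero. Consequently,
\begin{equation}\label{eq_ind}
\int_\Gamma\prod_{j\in J}\re(\omega_je_{d_j})=0
\end{equation}
for all non-empty finite sets $J$ and all scalars $\omega_j$.

\section{Lacunary functions}\label{s_lac}

\subsection{Growth of powers}

Given unimodular scalars $\omega_j$, put $y_j=\re(\omega_je_{d_j})$.
Part (i) of the next lemma is Rudin's inequality.

\begin{lemma}\label{l_rudin}
There is an absolute constant $C$ such that

(i) \ $\|\sum_j b_jy_j\|_{L^r(\Gamma)}\leq C\sqrt r\,\|b\|_2$ whenever $b\in\ell^2$ and $2\leq r<\infty$;

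(ii) $\|(\sum_j b_jy_j)^l\|_{(p)}\leq (Cl^{1/p'}\|b\|_p)^l$ whenever $1<p<2$, $b\in\ell^p$
and $l\in\bb{N}$.
\end{lemma}

\begin{proof}
(i) We may assume that $b$ is real and finitely supported. Since
$e^{b_jy_j}\leq\cosh b_j+y_j\sinh b_j$, identity (\ref{eq_ind}) gives
$$\int_\Gamma\exp\Big(\sum_j b_jy_j\Big)\leq\prod_j\cosh b_j\leq e^{\|b\|_2^2/2}.$$
Applied to all real multiples of $b$, this subgaussian bound yields (i).

(ii) Consider the $l$-linear map
$(b^1,\dots,b^l)\mapsto\prod_{i=1}^l\sum_jb^i_jy_j$. It is a contraction from
$(\ell^1)^l$ into $A^1$. By H\"older's inequality and (i), its norm from $(\ell^2)^l$ into
$A^2$ is at most $(C\sqrt l)^l$. Multilinear complex interpolation
\cite[Theorem 4.4.1]{bl}, with parameter $2/p'$, gives the claim.
\end{proof}

\begin{lemma}\label{l_pow}
Let $1<p<2$, let $M>p'$ be an integer and $\beta=M/(M-1)$, so that $1<\beta<p$.
Let $u=\sum_j j^{-1/\beta}y_j$. There is $B>0$ such that
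$$\|u^n\|_{(p)}\leq (Bn^{1/M})^n,\qquad n\in\bb{N}.$$
\end{lemma}

\begin{proof}
Write $u=v+w$, where $v$ is the sum of the first $n$ terms. Then
$\|v\|_{(1)}\leq Mn^{1/M}$, while
$(\sum_{j>n}j^{-p/\beta})^{1/p}\leq Cn^{1/p-1/\beta}$.
Since $1/p'+1/p-1/\beta=1/M$, Lemma \ref{l_rudin} (ii) shows that
$\|w^l\|_{(p)}\leq(Cn^{1/M})^l$ for $0\leq l\leq n$.
Now expand $(v+w)^n$ by the binomial formula.
\end{proof}

\subsection{Fourier decay}

Fix $k\in\bb{N}$ and $0<\beta<2$. Relabel $(d_j)$ as a family $(d_{i,j})$, where
$1\leq i\leq k$ and $j\in\bb{N}$. For unimodular scalars $\omega_{i,j}$, let
\begin{equation}\label{eq_u}
u_i=\sum_{j=1}^\infty j^{-1/\beta}\re(\omega_{i,j}e_{d_{i,j}}),
\qquad u=(u_1,\dots,u_k).
\end{equation}
The series converge in $L^2(\Gamma)$ by Lemma \ref{l_rudin}, and in $A^1$ if $\beta<1$.
Set
$$\varepsilon(t)=\|e^{it\cdot u}\|_{(\infty)},\qquad t\in\bb{R}^k.$$

\begin{proposition}\label{p_decay}
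The scalars $\omega_{i,j}$ can be chosen in such a way that, for every $\theta\in(0,1]$,
there is $c>0$ with
\begin{equation}\label{eq_decay}
\int_{\bb{R}^k}e^{c|t|^\beta}\varepsilon(t)^\theta\,dt<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Let the $\omega_{i,j}$ be independent and uniformly distributed on the unit circle.
For bounded $h$, we have
$$\|h\|_{(4)}^4=\iiint h(\gamma)\,\overline{h(\gamma+\alpha)}\,
\overline{h(\gamma+\alpha')}\,h(\gamma+\alpha+\alpha')\,d\gamma\,d\alpha\,d\alpha'.$$
Let $u^{(n)}$ be obtained by keeping the terms with $j\leq n$ in (\ref{eq_u}), and put
$$z_{i,j}=\big|1-e_{d_{i,j}}(\alpha)\big|\,\big|1-e_{d_{i,j}}(\alpha')\big|\in[0,4].$$
Taking expectations, we obtain
$$\bb{E}\,\|e^{it\cdot u^{(n)}}\|_{(4)}^4=\iint\prod_{i\leq k}\prod_{j\leq n}
J_0\big(t_ij^{-1/\beta}z_{i,j}\big)\,d\alpha\,d\alpha',$$
where $J_0(x)=\frac1{2\pi}\int_0^{2\pi}e^{ix\cos s}ds$.
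We have $J_0(x)=1-x^2/4+O(x^4)$ near zero, $|J_0(x)|<1$ for $x\neq0$, and
$J_0(x)\to0$ at infinity. Hence there is $c_0\in(0,1/16]$ with
$|J_0(x)|\leq1-c_0\min\{x^2,16\}$ for all real $x$.

Choose $i$ with $|t_i|\geq|t|/\sqrt k$, let $N=\lfloor|t_i|^\beta\rfloor$ and suppose that
$n\geq N$. For $j\leq N$ we have $|t_i|j^{-1/\beta}\geq1$, so the factor with index $(i,j)$
has modulus at most
$$1-c_0z_{i,j}^2=1-4c_0\big(1-\re e_{d_{i,j}}(\alpha)\big)\big(1-\re e_{d_{i,j}}(\alpha')\big).$$
All other factors have modulus at most $1$. By (\ref{eq_ind}), the integral of the
product of these $N$ majorants is $(1-4c_0)^N$.
Since $e^{it\cdot u^{(n)}}\to e^{it\cdot u}$ in $L^2(\Gamma)$, bounded convergence gives
$$\bb{E}\,\varepsilon(t)^4\leq\bb{E}\,\|e^{it\cdot u}\|_{(4)}^4\leq Ce^{-c|t|^\beta}.$$
By Jensen's inequality, $\bb{E}\,\varepsilon(t)^\theta\leq Ce^{-c\theta|t|^\beta/4}$.
Thus, for each $\theta$, (\ref{eq_decay}) holds almost surely with a suitable constant.
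As $\varepsilon\leq1$, it suffices to consider $\theta=1,\frac12,\frac13,\dots$.
\end{proof}

The connection with level sets is as follows. Formally, the measure carried by $\{u=s\}$ is
$$\delta(u-s)=(2\pi)^{-k}\int_{\bb{R}^k}e^{-it\cdot s}e^{it\cdot u}\,dt,$$
and its transversal derivatives are the derivatives in $s$.
Since $\|e^{it\cdot u}\|_{(2)}=1$, we have
\begin{equation}\label{eq_q}
\|e^{it\cdot u}\|_{(p')}\leq\varepsilon(t)^\theta,\qquad 1\leq p<2.
\end{equation}
By (\ref{eq_decay}), all these derivatives have Fourier coefficients in $\ell^{p'}(D)$.
In the proofs, we use them only through the densities of push-forward measures.

\section{Generators of invariant subspaces}\label{s_gen}

\subsection{Failure of finite generation}

Let $G$ be a locally compact abelian group with an infinite discrete subgroup $D$.
Fix $k\in\bb{N}$, and let $u$ be given by Proposition \ref{p_decay} with $\beta=1/2$.
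Define $U=(U_1,\dots,U_k):\widehat G\to\bb{R}^k$ by $U(\gamma)=u(\gamma|_D)$.
Since $u_i\in A^1$, each $U_i$ is the Fourier transform of a finite measure on $D$.

Fix $\psi\in C_c(G)$. For $f,g\in L^1(G)\cap L^2(G)$, let $\nu_{f,g}$ be the image
under $U$ of the finite complex measure $|\hat\psi|^2\hat f\,\overline{\hat g}\,d\gamma$.

\begin{lemma}\label{l_tomas}
The measure $\nu_{f,g}$ has a smooth density $\rho_{f,g}$ on $\bb{R}^k$.
For $1\leq p<2$ and every multi-index $\alpha$, there is $C$, independent of $f$ and $g$, such that
$$\|\partial^\alpha\rho_{f,g}\|_\infty\leq C\|f\|_p\|g\|_p.$$
\end{lemma}

\begin{proof}
Let $\kappa_t\in\ell^1(D)$ be the sequence of coefficients of $e^{it\cdot u}$, viewed as a
measure on $G$. Let $\varphi\in C_c(G)$ satisfy $\hat\varphi=|\hat\psi|^2$, and put
$T_tf=\kappa_t*\varphi*f$. By Plancherel's theorem,
$$\int_{\bb{R}^k}e^{it\cdot v}\,d\nu_{f,g}(v)=\int_G (T_tf)\,\bar g.$$
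The norm of $T_t$ on $L^2(G)$ is $\|\hat\psi\|_\infty^2$, because $U$ is real.
Its norm from $L^1(G)$ into $L^\infty(G)$ is at most
$$\|\kappa_t*\varphi\|_\infty\leq\varepsilon(t)\sup_{x\in G}\sum_{d\in D}|\varphi(x-d)|
\leq C\varepsilon(t).$$
By the Riesz--Thorin theorem, its norm from $L^p(G)$ into $L^{p'}(G)$ is at most
$C\varepsilon(t)^\theta$. The Fourier transform of $\nu_{f,g}$ is therefore bounded by
$C\varepsilon(t)^\theta\|f\|_p\|g\|_p$. The statement follows from (\ref{eq_decay}) and Fourier inversion.
\end{proof}

\begin{proposition}\label{p_k}
Let $0\neq\sigma\in L^1(G)\cap L^2(G)$. There exists $s\in\bb{R}^k$ with the following
property. If $f_1,\dots,f_k\in L^1(G)\cap L^2(G)$ are given by
$\hat f_i=(U_i-s_i)\hat\sigma$, and $1\leq p<2$, then the invariant subspace $X$ of $L^p(G)$ that they
generate cannot be generated by fewer than $k$ elements.
\end{proposition}

\begin{proof}
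Choose $\psi\in C_c(G)$ so that $\hat\psi\hat\sigma$ is not identically zero, and then
$s$ with $\rho_{\sigma,\sigma}(s)>0$. The form $(f,g)\mapsto\rho_{f,g}(s)$ is sesquilinear,
positive semi-definite and translation invariant, and it is continuous in the $L^p$-norm by
Lemma \ref{l_tomas}. Hence $x\mapsto\rho_{\lambda_x\sigma,\sigma}(s)$ is a non-zero
continuous positive definite function. By Bochner's theorem, there is a non-zero finite
positive measure $\mu$ on $\widehat G$ such that
\begin{equation}\label{eq_mu}
\rho_{P*\sigma,P*\sigma}(s)=\int_{\widehat G}|\hat P|^2\,d\mu
\end{equation}
for all finitely supported measures $P$ on $G$.

Let $f=\sum_{i=1}^kP_i*f_i$, where the $P_i$ are finitely supported measures.
Such functions are dense in $X$. Multiplying a measure on $\widehat G$ by $U_i$ multiplies
its image under $U$ by the $i$-th coordinate. Thus,
$$\rho_{f,f}(v)=\sum_{i,j=1}^k(v_i-s_i)(v_j-s_j)\,\rho_{P_i*\sigma,P_j*\sigma}(v),
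\qquad v\in\bb{R}^k.$$
Evaluate the Laplacian of both sides at $v=s$. By (\ref{eq_mu}) and Lemma \ref{l_tomas},
$$2\sum_{i=1}^k\int_{\widehat G}|\hat P_i|^2\,d\mu=(\Delta\rho_{f,f})(s)\leq C\|f\|_p^2.$$
It follows that $f\mapsto(\hat P_1,\dots,\hat P_k)$ is well-defined and extends to a bounded
operator
$$\Theta:X\to L^2(\widehat G,\mu;\bb{C}^k).$$
It satisfies $\Theta(\lambda_xf)(\gamma)=\gamma(x)\Theta(f)(\gamma)$, and $\Theta(f_i)$ is the
constant function equal to the $i$-th standard basis vector of $\bb{C}^k$.

Suppose that $g_1,\dots,g_r$ generate $X$. Then each $\Theta(f_i)$ is an $L^2(\mu)$-limit
of functions of the form $\sum_{l=1}^r\hat Q_l\,\Theta(g_l)$, with $Q_l$ finitely supported.
Pass to subsequences that converge almost everywhere. For $\mu$-almost every $\gamma$,
the span of $\Theta(g_1)(\gamma),\dots,\Theta(g_r)(\gamma)$ then contains the standard basis of
$\bb{C}^k$. Since $\mu\neq0$, we conclude that $r\geq k$.
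\end{proof}

\begin{theorem}\label{th_nfg}
Let $G$ be a non-compact locally compact abelian group. There is a countable subset of
$L^1(G)\cap L^2(G)$ which, for every $1\leq p<2$, generates an invariant subspace of $L^p(G)$
that is not finitely generated.
\end{theorem}

\begin{proof}
By Remark \ref{r_red}, we may assume that $G$ has an infinite discrete subgroup: in the
other case, an example in $\ell^p(G/K)$ is also an example in $L^p(G)$.

Since $\widehat G$ is not discrete, it contains a sequence of pairwise disjoint non-empty
open sets. By the regularity of $L^1(G)$, there are non-zero $\sigma_k,\chi_k\in L^1(G)$, with
compactly supported Fourier transforms, such that $\chi_k*\sigma_k=\sigma_k$ and
$\chi_k*\sigma_l=0$ for $l\neq k$. In particular, $\sigma_k\in L^2(G)$.
For each $k$, apply Proposition \ref{p_k} to $\sigma_k$. We obtain $k$ functions,
independent of $p$, which generate a subspace $X_k\subseteq L^p(G)$ requiring $k$ generators.

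Let $X$ be the closed span of all $X_k$. Convolution with $\chi_k$ is bounded, commutes with
translations, fixes $X_k$ pointwise and annihilates $X_l$ for $l\neq k$. It therefore maps $X$ onto
$X_k$. If $X$ had $r$ generators, then so would $X_{r+1}$, a contradiction.
\end{proof}

\begin{remark}\rm
The exponent $4/3$ is the largest $p$ for which Young's inequality places the convolution of
two $L^p$-functions in $L^2$. Lemma \ref{l_tomas} has no such restriction, because it
interpolates the operators $T_t$ one at a time, before integrating in $t$.
\end{remark}

\subsection{Single generation}

For the remaining exponents, the answer is the opposite one.

\begin{theorem}\label{th_single}
Let $G$ be a non-compact second countable locally compact abelian group and
$2\leq p<\infty$. Every invariant subspace $X$ of $L^p(G)$ is singly generated.
\end{theorem}

\begin{proof}
For $p=2$, this follows from Wiener's description of $X$. Let $p>2$.
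For $g\in X$ and $\eta>0$, let $V_{g,\eta}$ be the set of all $z\in X$ such that some linear
combination of translates of $z$ is at distance less than $\eta$ from $g$. This set is open.
Since $X$ is separable, by Baire's theorem it suffices to show that it is dense.

Fix $f\in X$ and $N\in\bb{N}$, and let $R=\|f\|_p+\|g\|_p+1$. Choose $f',g'\in C_c(G)$ within
$N^{-2}$ of $f$ and $g$, respectively. Put $S=\supp f'\cup\supp g'$ and $K=S-S$.
As $G$ is not compact, we can choose $x_1,\dots,x_N\in G$ inductively with
$$x_n\notin K+\Big\{\sum_{j<n}\epsilon_jx_j:\epsilon_j\in\{0,\pm1,\pm2\}\Big\}.$$
Then each of the four families of sets
$$(S+x_j)_j,\quad (S-x_j)_j,\quad (S+x_i-x_j)_{i>j},\quad (S+x_i-x_j)_{i<j}$$
is pairwise disjoint. Define
$$z=f+N^{-1/2}\sum_{j}\lambda_{x_j}g\in X,\qquad w=N^{-1/2}\sum_j\lambda_{-x_j}z,$$
so that
$$w-g=N^{-1/2}\sum_j\lambda_{-x_j}f+N^{-1}\sum_{i\neq j}\lambda_{x_i-x_j}g.$$
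Replacing $f$ and $g$ by $f'$ and $g'$ in these sums, and using disjointness, we find that
\begin{align*}
\|z-f\|_p&\leq RN^{1/p-1/2}+N^{-1},\\
\|w-g\|_p&\leq RN^{1/p-1/2}+2RN^{2/p-1}+2N^{-1}.
\end{align*}
Both bounds tend to zero as $N\to\infty$. Thus $f$ lies in the closure of $V_{g,\eta}$.
\end{proof}

\begin{corollary}
Let $G$ be a non-compact second countable locally compact abelian group and $1\leq p<\infty$.
The following are equivalent:

(i) \ \ every invariant subspace of $L^p(G)$ is singly generated;

(ii) \ every invariant subspace of $L^p(G)$ is finitely generated;

(iii) $p\geq2$.
\end{corollary}

\section{Intersections of invariant subspaces}\label{s_int}

\subsection{Analytic dependence on the level}

Let $D$ be an infinite discrete abelian group and $1<p<2$. Fix an integer $M>p'$ and put
$\beta=M/(M-1)$. Let $u$ be the real function given by Proposition \ref{p_decay}
for this $\beta$ and $k=1$. For $h\in A^p$, define
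$$H_h(z)=\frac1{2\pi}\int_{\bb{R}}e^{-itz}\Big(\int_\Gamma he^{itu}\Big)\,dt,
\qquad z\in\bb{C}.$$

\begin{lemma}\label{l_H}
There exist $C,\tau>0$ such that, for all $h\in A^p$:

(i) \ \ $H_h$ is entire and $|H_h(z)|\leq C\|h\|_{(p)}e^{\tau|z|^M}$;

(ii) \ $\int_{\bb{R}}H_h(s)\,ds=\int_\Gamma h$;

(iii) if $\Phi$ is entire and $\Phi(u)h\in A^p$, then $H_{\Phi(u)h}=\Phi H_h$.
\end{lemma}

\begin{proof}
By (\ref{eq_q}), the inner integral is bounded by $\|h\|_{(p)}\varepsilon(t)^\theta$.
As $\beta$ and $M$ are conjugate exponents, there is $\tau$ such that
$|t||z|\leq c|t|^\beta+\tau|z|^M$, where $c$ is the constant in (\ref{eq_decay}).
This proves (i).

By Fourier inversion, the restriction of $H_h$ to $\bb{R}$ is the continuous density of the
image of the measure $h\,d\gamma$ under $u$. This gives (ii), as well as the identity in
(iii) on the real line. The latter extends to $\bb{C}$ by analyticity.
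\end{proof}

Thus the functions $H_h$ cannot have too many zeros. The next lemma shows that a fixed
proportion of the maximal number of zeros can be prescribed, by functions close to $1$.

\begin{lemma}\label{l_Phi}
There is $L>0$ with the following property. Suppose that $a_l\geq Ll$, $l\in\bb{N}$, and let
$$\Phi_n(z)=\prod_{l\geq n}\Big(1-\frac{z^{2M}}{a_l^2}\Big).$$
Then $\Phi_n(u)\in A^p$ and $\|\Phi_n(u)-1\|_{(p)}\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Write $\Phi_n(z)=1+\sum_{r\geq1}c_{n,r}z^{2Mr}$. Comparison with the product
$$\prod_{l\geq1}\Big(1+\frac{x^2}{L^2l^2}\Big)=\frac{\sinh(\pi x/L)}{\pi x/L}$$
gives $|c_{n,r}|\leq(\pi/L)^{2r}/(2r)!$. Let $B$ be as in Lemma \ref{l_pow} and
$L=2\pi eMB^M$. Using $(2r)!\geq(2r/e)^{2r}$, we obtain
$$|c_{n,r}|\,\|u^{2Mr}\|_{(p)}\leq\Big(\frac{\pi e}{2rL}\Big)^{2r}B^{2Mr}(2Mr)^{2r}=4^{-r}.$$
Hence the series $1+\sum_rc_{n,r}u^{2Mr}$ converges in $A^p$. Its sum is $\Phi_n(u)$, since it
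also converges pointwise to that function. For fixed $r$, we have
$|c_{n,r}|\leq(\sum_{l\geq n}a_l^{-2})^r\to0$. Dominated convergence completes the proof.
\end{proof}

\begin{proposition}\label{p_m}
There exist $m\in\bb{N}$ and exhaustions $(E_n^{(i)})_n$, $i=0,\dots,m-1$, of $\ell^p(D)$
such that
$$E_n^{(0)}\cap\dots\cap E_n^{(m-1)}=\{0\},\qquad n\in\bb{N}.$$
In particular, $\ell^p(D)$ fails the intersection property.
\end{proposition}

\begin{proof}
With $\tau$ and $L$ as in Lemmas \ref{l_H} and \ref{l_Phi}, choose an integer
$m>L\tau e^M$. Put $a_{l,i}=L(l+i/m)$ and
$$E_n^{(i)}=\big\{h\in A^p:H_{e_dh}(a_{l,i}^{1/M})=0\mbox{ for all }d\in D,\ l\geq n\big\}.$$
By Lemma \ref{l_H} (i), these are invariant subspaces, and they increase with $n$.

Fix $i$, and let $\Phi_n$ be associated with the sequence $(a_{l,i})_l$ as in Lemma \ref{l_Phi}.
It vanishes at $a_{l,i}^{1/M}$ for $l\geq n$. By Lemma \ref{l_H} (iii),
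$H_{e_d\Phi_n(u)}=\Phi_nH_{e_d}$, and so $\Phi_n(u)\in E_n^{(i)}$.
The closure of $\bigcup_nE_n^{(i)}$ is therefore an invariant subspace containing the
constant function $1$. It follows that $(E_n^{(i)})_n$ is an exhaustion.

Let $h\in\bigcap_iE_n^{(i)}$ and $d\in D$, and suppose that $H=H_{e_dh}$ is not identically
zero. Let $N(r)$ be the number of its zeros in $\{0<|z|\leq r\}$.
Since $H$ vanishes at $(Lj/m)^{1/M}$ for every integer $j\geq nm$, we have
$$N(r)\geq\frac mL\,r^M-nm.$$
On the other hand, Jensen's formula and Lemma \ref{l_H} (i) give
$$N(r)\leq\int_r^{er}\frac{N(x)}x\,dx\leq\tau e^Mr^M+O(1),\qquad r\to\infty.$$
This contradicts the choice of $m$. Hence $H=0$, and $\int_\Gamma e_dh=0$ by
Lemma \ref{l_H} (ii). As $d$ is arbitrary, $h=0$.

For the last statement, let $i$ be the least index such that
$E_n^{(0)}\cap\dots\cap E_n^{(i)}=\{0\}$ for all $n$. Then $i\geq1$, and there is $n_0$ with
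$$F:=E_{n_0}^{(0)}\cap\dots\cap E_{n_0}^{(i-1)}\neq\{0\}.$$
For every $n$, the space $F\cap E_n^{(i)}$ is contained in
$E_{n'}^{(0)}\cap\dots\cap E_{n'}^{(i)}=\{0\}$, where $n'=\max\{n,n_0\}$.
\end{proof}

\begin{remark}\rm
The same construction gives an element of $\ell^p(D)$ whose Fourier transform has modulus at
least $1$ almost everywhere, but whose translates do not span $\ell^p(D)$.
Indeed, $H_1\neq0$ by Lemma \ref{l_H} (ii), so there is $z_0$ with $\operatorname{Im}z_0\geq1$
and $H_1(z_0)\neq0$. By Lemma \ref{l_H} (iii), the non-zero bounded functional
$h\mapsto H_h(z_0)$ annihilates $e_d(u-z_0)$ for all $d$.
\end{remark}

\subsection{Functorial properties}

\begin{lemma}\label{l_indu}
Let $G$ be a unimodular locally compact group and $D\subseteq G$ be a discrete subgroup.
There is a map $X\mapsto\tilde X$, from the invariant subspaces of $\ell^p(D)$ to those of
$L^p(G)$, which preserves intersections and exhaustions, and is such that $\tilde X=\{0\}$
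if and only if $X=\{0\}$.
\end{lemma}

\begin{proof}
For $\varphi,\psi\in C_c(G)$, define
$$(R_\varphi f)(d)=(\varphi*f)(d)=\int_G\varphi(dy^{-1})f(y)\,dy,\qquad
(T_\psi a)(y)=\sum_{d\in D}\psi(yd^{-1})a(d).$$
If $K\subseteq G$ is compact, then $D\cap Ky$ has at most as many elements as the finite set
$D\cap KK^{-1}$. Schur's test thus shows that $R_\varphi:L^p(G)\to\ell^p(D)$ and
$T_\psi:\ell^p(D)\to L^p(G)$ are bounded. Set
$$\tilde X=\{f\in L^p(G):R_\varphi f\in X\mbox{ for all }\varphi\in C_c(G)\}.$$
This space is closed, and it is invariant because
$\varphi*\lambda_xf=(\varphi*\delta_x)*f$. The map $X\mapsto\tilde X$ clearly preserves
intersections and inclusions, and sends $\{0\}$ to $\{0\}$.

The operator $R_\varphi T_\psi$ is left convolution by the finitely supported function
$(\varphi*\psi)|_D$. Hence $T_\psi X\subseteq\tilde X$. If $\psi\neq0$ has sufficiently small support,
then $T_\psi$ is injective, so $X\neq\{0\}$ implies $\tilde X\neq\{0\}$.
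Finally, if $(E_n)$ is an exhaustion, then the closure of $\bigcup_n\tilde E_n$ contains
$T_\psi\delta_e=\psi$ for every $\psi\in C_c(G)$.
\end{proof}

\begin{theorem}\label{th_int}
Let $1<p<2$. Suppose that $G$ is either a non-compact locally compact abelian group, or a
unimodular locally compact group with an infinite discrete abelian subgroup.
Then there exist an exhaustion $(E_n)$ of $L^p(G)$ and an invariant subspace $F\neq\{0\}$
such that $E_n\cap F=\{0\}$ for all $n$.
\end{theorem}

\begin{proof}
If $G$ has an infinite discrete abelian subgroup, combine Proposition \ref{p_m} with
Lemma \ref{l_indu}. Otherwise, we are in the second case of Remark \ref{r_red}.
Proposition \ref{p_m} provides suitable subspaces $E_n'$ and $F$ of $\ell^p(G/K)$, and
we set $E_n=Q^{-1}(E_n')$.
\end{proof}

\section{Applications to $\ell^p$-dimension}\label{s_dim}

Monod and Petersen \cite{mp} proved that $\ell^p(G)$ fails the intersection property if
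$2<p<\infty$ and $G$ is a discrete group with an infinite elementary amenable subgroup.
We can now answer Gaboriau's question for these groups and all exponents.

\begin{corollary}\label{c_gab}
Let $G$ be a discrete group with an infinite elementary amenable subgroup, and
$1\leq p<\infty$. Then $\ell^p(G)$ has the intersection property if and only if
$p=1$ or $p=2$.
\end{corollary}

\begin{proof}
If $p=1$, some member of any exhaustion contains an invertible element of the algebra
$\ell^1(G)$. Being a left ideal, it is the whole algebra. If $p=2$, von Neumann dimension
satisfies $\dim E_n\to1$ and $\dim(E_n\cap F)\geq\dim E_n+\dim F-1$, which is eventually positive.
The case $p>2$ is the theorem of \cite{mp}.

Let $1<p<2$. An infinite elementary amenable group either has an element of infinite order or
is locally finite \cite{chou}, and every infinite locally finite group has an infinite
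abelian subgroup \cite{hk}. In both cases, Theorem \ref{th_int} applies.
\end{proof}

Finally, no function on the invariant subspaces of $\ell^p(G)$, $1<p<2$, can share the basic
properties of von Neumann dimension.

\begin{corollary}
Let $1<p<2$ and let $G$ be a discrete group with an infinite abelian subgroup.
Suppose that $\dim_p$ assigns a number in $[0,1]$ to each invariant subspace of $\ell^p(G)$,
and that $\dim_pE_n\to1$ for every exhaustion $(E_n)$. Then both of the following
statements are false:

(i) \ $\dim_pF>0$ for all $F\neq\{0\}$, and $\dim_pE+\dim_pF\leq1$ whenever $E\cap F=\{0\}$;

(ii) $\dim_p\{0\}=0$, and $\dim_p(E\cap F)\geq\dim_pE+\dim_pF-1$ for all $E$ and $F$.
\end{corollary}

\begin{proof}
For the subspaces of Theorem \ref{th_int}, statement (i) would give
$0<\dim_pF\leq1-\dim_pE_n\to0$.
By Proposition \ref{p_m} and Lemma \ref{l_indu}, there are exhaustions $(E_n^{(i)})_n$,
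$0\leq i<m$, of $\ell^p(G)$ with $\bigcap_iE_n^{(i)}=\{0\}$ for all $n$.
Statement (ii) would give
$$0\geq\sum_{i=0}^{m-1}\dim_pE_n^{(i)}-(m-1)\longrightarrow1.$$
\end{proof}

\begin{remark}\rm
Our construction takes place inside an infinite abelian subgroup. It does not decide the
intersection property for infinite discrete groups all of whose abelian subgroups are finite.
\end{remark}

\end{document}
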